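\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\per}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

\title{One can hear the convexity of a polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{isospectral; polygons; convexity; wave trace; diffraction; analytic continuation. MSC primary 58J53, secondary 35P20.}

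\begin{document}

\begin{abstract}
We prove that planar polygons with the same Dirichlet spectrum, or the same Neumann spectrum, have the same largest interior angle. In particular, a polygon isospectral to a convex polygon is convex. The proof uses an exact formula for the wave trace, in which each length of a closed orbit contributes an analytic function of time. We continue these functions to a second sheet and estimate them at infinity. On the double of the polygon, the orbits that close up after a reflection decay at a rate governed by the largest corner they meet. We then show that the shortest such orbits through the largest corners cannot cancel, even when many orbits have the same length.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove the following theorem.

\begin{theorem}\label{th:main}
Let $P_1$ and $P_2$ be polygons in $\R^2$ with the same Dirichlet spectrum or the same Neumann spectrum. Then their largest interior angles are equal. In particular, $P_1$ is convex if and only if $P_2$ is convex.
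\end{theorem}

The polygons may have holes and different numbers of sides, and we make no genericity or irrationality assumption. Thus a polygon that is spectrally determined among convex polygons is spectrally determined among all polygons.

The proof starts from the method of reflections, which splits the wave trace into a direct and a reflected term on the double of the polygon. We compute both terms exactly. The wave trace is analytic between consecutive lengths of closed orbits, and on passing a length $L$ it changes by a function $W_L$ that is analytic on all of $(L,\infty)$. The usual wave invariants describe $W_L(t)$ as $t\downarrow L$. We use instead its behavior as $t\to\infty$. In the reflected term, a corner of angle $\alpha$ produces the power $t^{-2\pi/\alpha}$, and orbits that meet only smaller corners decay faster. So we can study the largest corners without knowing the other orbits, many of which may be shorter.

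The remaining difficulty is that orbits through the largest corners contribute with both signs. For example, a side joining two reflex vertices and a perpendicular dropped from a reflex vertex have opposite signs, and they may have the same length. To separate them we show that the decay estimates survive analytic continuation to another sheet.

\section{Background}

Kac \cite{Ka} asked whether the eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of $\Delta=-\partial_x^2-\partial_y^2$ determine a planar domain. Gordon, Webb and Wolpert \cite{GWW} showed that they do not, with a pair of non-convex polygons. One may still ask which geometric properties can be heard, and Lu and Rowlett \cite{LR1} mention convexity and smoothness of the boundary in this connection. The presence of corners is treated in \cite{LR2,NRS}. Theorem \ref{th:main} answers the question about convexity for polygons. It does not decide whether isospectral convex polygons are congruent.

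Positive results for Euclidean polygons have mostly compared two members of a small family. Triangles were treated by Durso \cite{Du} and Grieser--Maronna \cite{GM}, parallelograms in \cite{LR1}, and non-obtuse trapezoids by Hezari, Lu and Rowlett \cite{HLR1,HLR2}. Enciso and G\'omez-Serrano \cite{EG} allow a competitor with any number of sides. They prove that regular polygons, and some others, are determined among \emph{convex} polygons, and they explain why their extremal argument fails without convexity. Theorem \ref{th:main} removes that hypothesis. For hyperbolic polygons, U\c{c}ar \cite{Uc} recovered all the angles from the heat invariants. This is not possible for Euclidean polygons, whose heat trace has only three terms and an exponentially small remainder \cite{BS,Ma}.

The theory of diffraction at a corner goes back to Sommerfeld \cite{So}; see also Cheeger--Taylor \cite{CT}. Leading singularities of the wave trace at diffractive orbits were computed by Hillairet \cite{Hi}. Orbits on shadow boundaries were studied by Bogomolny--Pavloff--Schmit \cite{BPS} and Ford--Hassell--Hillairet \cite{FHH}. An exact multiple diffraction series for the Green function was found by \v{S}\v{t}ov\'\i\v{c}ek \cite{St} for flux lines and by Hannay and Thain \cite{HT} for polygons. Giraud \cite{Gi} used it to explain how isospectral polygons can have different diffractive orbits. We use this series too, and we prove it in the form we need. The idea of continuing orbit contributions to complex lengths goes back to Balian--Bloch \cite{BB} and Voros \cite{Vo}.

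Section \ref{s:inv} describes the invariants and states the trace formula and the decay estimates. These are proved in \S\ref{s:props}, and Theorem \ref{th:main} is deduced in \S\ref{s:main}.

\section{Spectral invariants of polygons}\label{s:inv}

\begin{defn}
A \emph{polygon} is a bounded connected open set $P\subset\R^2$ whose boundary is a finite union of disjoint simple closed polygonal curves. The interior angle at a vertex $v$ is $\alpha_v\in(0,2\pi)\setminus\{\pi\}$, and we put
\[ \mu_v=\pi/\alpha_v>1/2. \]
The vertex is \emph{reflex} if $\alpha_v>\pi$, and \emph{diffractive} if $\mu_v\notin\Z$.
\end{defn}

\subsection{Heat invariants}
For either boundary condition, the heat trace determines the area, the perimeter and the number
\[ \sum_v\frac{\pi^2-\alpha_v^2}{24\pi\alpha_v}; \]
see \cite{BS,NRS}. We need these only for the following special case.

\begin{prop}\label{p:heat}
Theorem \ref{th:main} holds if neither polygon has an angle larger than $\pi/2$.
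\end{prop}

\begin{proof}
Each polygon is then a triangle or a rectangle. The third invariant is $1/4$ for rectangles and at least $1/3$ for triangles. Two triangles with the same three invariants are congruent \cite{GM}.
\end{proof}

\subsection{Wave invariants}
We use the tempered distribution $w(t)=\sum_j\cos(t\sqrt{\lambda_j})$.

\subsubsection{Chains on the double}
Glue two copies of $P$ along their boundaries. The result is a closed oriented flat surface $X$, with a cone point of angle $2\alpha_v$ at each vertex. Let $\cR$ be the reflection that exchanges the copies. The even and odd parts of the Friedrichs Laplacian on $X$ are the Neumann and Dirichlet Laplacians on $P$.

A \emph{segment} is a geodesic arc of positive length with no diffractive point in its interior. It may pass through a non-diffractive cone point, where it continues as a straight line in the local cover by the plane. A \emph{chain} $c$ between regular points $x$ and $y$ consists of $n+1$ consecutive segments, $n\ge0$, that meet at diffractive points $v_1,\dots,v_n$. We call these points the \emph{joints}. The segments have lengths $r_0,\dots,r_n$, with sum $|c|$. Let $\theta_j\in\R/2\alpha_{v_j}\Z$ be the oriented angle from the incoming to the outgoing segment at $v_j$, both viewed as rays from $v_j$.

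Sommerfeld's diffraction coefficient is
\begin{equation}\label{e:S}
S_v(\theta)=-\frac1{2\alpha_v}\,\frac{\sin\pi\mu_v}{\cos\mu_v\theta-\cos\pi\mu_v}.
\end{equation}
It is even and $2\alpha_v$-periodic, and it is $O(e^{-\mu_v|\Im\theta|})$ away from its poles. The poles are at $\theta\equiv\pm\pi$, where
\begin{equation}\label{e:pole}
S_v(\pm(\pi+e))=\frac1{2\pi e}+O(1).
\end{equation}
Hence, as distributions in $u\in\R$,
\begin{equation}\label{e:delta}
S_v(\pm(\pi+0)+iu)=S_v(\pm(\pi-0)+iu)+\delta(u).
\end{equation}
A joint with $\theta_j\equiv\pm\pi$ is \emph{aligned}. The \emph{shadow convention} is to read such an angle as $\pm(\pi+0)$.

Let $\iota$ be $\id$ or $\cR$. We call these the \emph{even} and \emph{odd} cases, and put $\sigma=1$ and $\sigma=-1$ respectively. A chain from $x$ to $\iota x$ is \emph{closed} if $d\iota$ maps its initial direction to its final direction.

\begin{defn}
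An \emph{orbit integral} of length $L=l_1+\dots+l_n$, with all $l_j>0$, is a function
\[ J(\kappa)=\int_{\R^n}e^{-\kappa h(s)}f(s)\cosh s_n\,ds,\qquad \kappa>0, \]
where
\[ h(s)=\sum_{j=1}^n l_j\cosh s_j,\qquad f(s)=\prod_{j=1}^nS_{v_j}(\theta_j+iu_j),\qquad u_j=s_j-s_{j-1},\quad s_0=\sigma s_n. \]
Here $n\ge2$ in the even case and $n\ge1$ in the odd case. If some joints are aligned, $f$ is a boundary value $f(s+i0\eta)$, where $\eta\in\R^n$ and $u_j(\eta)\neq0$ at those joints. Thus $J$ is the Laplace transform of the tempered distribution $h_*(f\cosh s_n)$, which is supported in $[L,\infty)$. The restriction of this distribution to $(L,\infty)$ is the \emph{profile} of $J$.
\end{defn}

A closed odd chain $c$ with $n\geq1$ joints defines an orbit integral $J_c$, with $l_j=r_j$ for $j<n$ and $l_n=r_0+r_n$. The $u_j$ are linearly independent in the odd case, and we use the shadow convention at every aligned joint. The profile of $J_c$ is denoted by $b_c$.

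\subsubsection{The trace formula and the decay estimates}
The closed odd chains of a given length with at least one joint form finitely many families. Each family is obtained by sliding the base point $x$ along a segment, and $b_c$ is constant on it.

\begin{prop}\label{p:trace}
There is a set $\cL\subset(0,\infty)$, finite in each bounded interval, such that
\[ w(t)=-\frac{|P|}{2\pi t^2}+\mathrm{const}+\sum_{L\in\cL,\ L<t}W_L(t),\qquad t\in(0,\infty)\setminus\cL, \]
where $W_L=W_L^{\mathrm{even}}+W_L^{\mathrm{odd}}$ has the following form.
\begin{enumerate}
\item $W_L^{\mathrm{even}}$ is a finite linear combination of $t(t^2-L^2)^{-1/2}$, $t(t^2-L^2)^{-3/2}$ and profiles of even orbit integrals of length $L$.
\item $W_L^{\mathrm{odd}}=\pm\frac14\sum\ell_c\,b_c$. The sum is over the above families with $|c|=L$, and $\ell_c>0$ is the length of the segment traced by the base point. The sign is $+$ for Neumann and $-$ for Dirichlet conditions.
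\end{enumerate}
\end{prop}

We set $W_L=0$ for $L\notin\cL$. For $t_0\in(0,L)$, consider a loop that leaves $(L,\infty)$ into the upper half-plane, crosses the real axis at $t_0$, and returns through the lower half-plane. If an analytic function $b$ on $(L,\infty)$ continues along this loop to an analytic function on $(L,\infty)$, we call the result $b^{t_0}$.

\begin{prop}\label{p:decay}
Let $b$ be the profile of an orbit integral of length $L$, and let $\mu_*=\min_j\mu_{v_j}$. Then $b$ is analytic, and $b^{t_0}$ exists for almost every $t_0\in(0,L)$. As $t\to+\infty$, each of $b$ and $b^{t_0}$ has the form
\[
\begin{array}{ll}
O(t^{-2\mu_*}\log^nt)&\text{in the odd case,}\\[2pt]
c_0+O(t^{-2}\log^nt)&\text{in the even case,}\\[2pt]
c_0+c_2t^{-2}+O(t^{-4}\log^nt)&\text{in the even case if }\mu_*>1.
\end{array}
\]
The constants may depend on the branch.
\end{prop}

In particular $W_L$ is analytic on $(L,\infty)$. By Proposition \ref{p:trace}, it is the difference between $w$ just to the right of $L$ and the analytic continuation of $w$ from the left. Hence \emph{each function $W_L$ is a spectral invariant}.

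Let $\mu\in(1/2,2)\setminus\{1\}$. We call an analytic function $U$ on $(L,\infty)$ \emph{$\mu$-negligible} if $U$, and $U^{t_0}$ for almost every $t_0\in(0,L)$, have the form
\begin{equation}\label{e:negl}
c_0+c_2t^{-2}+o(t^{-2\mu}),\qquad t\to+\infty.
\end{equation}
These functions form a vector space. The two propositions give the following.

\begin{cor}\label{c:negl}
Suppose that $\mu_v\ge\mu$ for every vertex of $P$. Modulo $\mu$-negligible functions, $W_L$ equals the sum of those terms of $W_L^{\mathrm{odd}}$ that have a joint $v$ with $\mu_v=\mu$.
\end{cor}

\section{Proofs of Propositions \ref{p:trace} and \ref{p:decay}}\label{s:props}

We begin with the Green function $G$ of $\Delta+\kappa^2$ on $X$, for large real $\kappa$. Let $c$ be a chain from $x$ to $y$. Choose Euclidean charts at $x$ and $y$, the first positively oriented and the second of orientation $\sigma=\pm1$. Let $\varphi$ and $\varphi'$ be the directions of the first and last segments in these charts. Put
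\[ z=\varphi+is_0,\qquad z'=\varphi'+i\sigma s_n,\qquad \omega(z)=(\cos z,\sin z). \]
Dot products will be complex bilinear. Suppose that $m(z,z')$ is holomorphic, with at most exponential growth, in strips about $\Re z=\varphi$ and $\Re z'=\varphi'$. With the shadow convention, define
\[
G_c[m]=\frac1{4\pi}\int_{\R^{n+1}}m(z,z')\,e^{-\kappa\sum_{j=0}^nr_j\cosh s_j}\prod_{j=1}^nS_{v_j}\bigl(\theta_j+i(s_j-s_{j-1})\bigr)\,ds_0\cdots ds_n,
\]
and write $G_c=G_c[1]$. For $n=0$ this is the free Green function $K_0(\kappa|c|)/2\pi$.

Let $a$ and $a'$ be the other endpoints of the first and last segments, unfolded into the two charts. Then
\[ r_0\cosh s_0=(a-x)\cdot\omega(z),\qquad r_n\cosh s_n=(y-a')\cdot\omega(z'). \]
The diffraction coefficients depend on $(\varphi,s_0)$ and $(\varphi',s_n)$ only through $z$ and $z'$. So $x$ and $y$ enter the integral only through the exponential and the position of the two lines of integration. The next lemma expresses the cancellation across shadow boundaries.

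\begin{lemma}\label{l:shadow}
For $(\tilde x,\tilde y)$ sufficiently near $(x,y)$,
\begin{equation}\label{e:shadow}
\sum_{\tilde c}G_{\tilde c}[m]=G_c\bigl[m\,e^{\kappa(\tilde x-x)\cdot\omega(z)-\kappa(\tilde y-y)\cdot\omega(z')}\bigr],
\end{equation}
where $\tilde c$ runs over the chains from $\tilde x$ to $\tilde y$ that are close to $c$ as parametrized curves.
\end{lemma}

\begin{proof}
Suppose first that $\tilde x=x$. A nearby chain follows $c$ up to some joint $v_k$, with $v_0=x$, and then goes straight to $\tilde y$. It always exists for $k=n$. For $k<n$ it exists exactly when $\tilde y$ lies strictly to one side of the last segment, and the angles at $v_{k+1},\dots,v_n$, measured on that side, all equal $\pi$ modulo the cone angles.

On the right of \eqref{e:shadow}, move the line $\Re z'=\varphi'$ to the direction of the segment from $v_n$ to $\tilde y$. This gives the term $k=n$. A pole is crossed exactly when the chain with $k=n-1$ exists. By \eqref{e:delta} the residue sets $s_n=s_{n-1}$, so it is the right side of \eqref{e:shadow} with the joint $v_n$ forgotten. Repeating this step produces exactly the chains listed above. The case $\tilde y=y$ is symmetric.

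Now fix $\tilde x$, and apply the first case at every $\tilde y$ in a small disc. It shows that the left side of \eqref{e:shadow} is analytic in $\tilde y$, and that $\nabla_{\tilde y}$ acts by multiplying $m$ by $-\kappa\omega(z')$. By the second case, both sides have the same Taylor series at $\tilde y=y$.
\end{proof}

A chain of length at most $T$ can be cut into $O(1+T)$ short arcs, each in one of finitely many flat discs or cones. So it is determined by its endpoints and a word of length $O(1+T)$ in a finite alphabet, which records its joints and its unfolding. We call this word its \emph{type}. There are at most $Ce^{CT}$ types, and each is realized on a semialgebraic set of endpoints. For $T>0$, let $\chi$ be a translate of a fixed smooth cutoff, equal to $1$ on $(-\infty,T]$ and to $0$ on $[T+1,\infty)$.

\begin{lemma}[cf.\ \cite{St,HT}]\label{l:green}
For large $\kappa$ and distinct regular points $x,y$, we have $G(x,y)=\sum_cG_c$, summed over all chains from $x$ to $y$.
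\end{lemma}

\begin{proof}
Uniformly in $\theta$, the function $S_v(\theta+iu)$ is the sum of an $L^1$ function and boundedly many truncated Cauchy kernels. Convolution with it is therefore uniformly bounded on $L^2(\R)$. Estimating the two end factors in $L^2$ and the other exponentials in $L^\infty$ gives
\begin{equation}\label{e:Gbound}
|G_c|\le C^{n+1}e^{-\kappa|c|}(1+|\log r_0|)^{1/2}(1+|\log r_n|)^{1/2}.
\end{equation}
Since $n\le C(1+|c|)$, the series converges for large $\kappa$. More generally, for $m$ polynomial in $\omega(z')$, the series $u[m](y)=\sum_cG_c[m]$ converges locally uniformly away from $x$ and the cone points.

By Lemma \ref{l:shadow}, the sum $\sum_c\chi(|c|)G_c[m]$ is continuous in $y$, and it is piecewise smooth. Differentiating it and letting $T\to\infty$ gives $\nabla u[m]=u[-\kappa\omega(z')m]$. As $\omega\cdot\omega=1$, the function $u=u[1]$ satisfies $(\Delta+\kappa^2)u=0$. Near $x$ it differs from the free Green function by a bounded function. At distance $r$ from a cone point it is $O(|\log r|^{1/2})$, so by separation of variables it satisfies the Friedrichs condition. Hence $u=G(x,\cdot)$.
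\end{proof}

\begin{proof}[Proof of Proposition \ref{p:trace}]
\emph{Step 1: reflection.} Put
\[ Z_\iota(\kappa)=\int_X\sum_{c:\,x\to\iota x}G_c\;dx,\qquad Z=\tfrac12(Z_\id\pm Z_\cR). \]
The Green function of $P$ is $G(x,y)\pm G(x,\cR y)$; compare the corresponding identity for wave kernels in \cite{HLR1}. So $Z$ is the integral over the diagonal of this Green function minus the free one. It follows that
\[ Z(\kappa)-Z(\kappa_0)=\sum_j\Bigl(\frac1{\lambda_j+\kappa^2}-\frac1{\lambda_j+\kappa_0^2}\Bigr)+\frac{|P|}{2\pi}\log\frac\kappa{\kappa_0}. \]
Thus $(\kappa Z)''$ is the Laplace transform of $t^2w(t)+|P|/2\pi$ on $t\geq0$.

Fix $T>1$. By \eqref{e:Gbound}, inserting $\chi(|c|)$ in $Z_\iota$ changes it by $O(e^{-\kappa T})$ as $\kappa\to\infty$. The closed even chains without joints contribute constant multiples of $K_0(\kappa L)$, where $L$ is their length. We omit them from now on. The base points of all other closed chains with $|c|\le T+1$ lie on finitely many segments. Indeed, $x$ must lie between $a'$ and $a$ if there are joints, and on the axis of a glide reflection if there are none. Let $\Lambda$ be the union of these segments and the sides of $P$.

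\smallskip
\emph{Step 2: a primitive.} At $\iota x$ we use the chart transported from $x$ by $\iota$. Set
\[
m=\frac{\omega(z)-\omega(z')}{\kappa\,(\omega(z)-\omega(z'))\cdot(\omega(z)-\omega(z'))}
=\frac{\bigl(-\sin\frac{z+z'}2,\ \cos\frac{z+z'}2\bigr)}{2\kappa\sin\frac{z-z'}2}.
\]
This multiplier is allowed whenever $c$ is not closed, and the vector $G_c[m]$ does not depend on the chart. By Lemma \ref{l:shadow}, the vector field
\[ \Theta(x)=\sum_{c:\,x\to\iota x}\chi(|c|)\,G_c[m] \]
is continuous on $X\setminus\Lambda$. It is piecewise smooth, and since $\kappa(\omega(z)-\omega(z'))\cdot m=1$,
\begin{equation}\label{e:div}
\operatorname{div}\Theta=\sum\chi(|c|)G_c+\sum\chi'(|c|)\,\nabla|c|\cdot G_c[m].
\end{equation}

We claim that for fixed $\epsilon>0$ and large $\kappa$, uniformly over chains with $\varphi\not\equiv\varphi'$,
\begin{equation}\label{e:mbound}
|G_c[m]|\le C\kappa^Ne^{-\kappa|c|}\qquad\text{if }\epsilon\le|c|\le T+1.
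\end{equation}
There are $n+1$ factors with poles, and their arguments have real parts $\varphi-\varphi',\theta_1,\dots,\theta_n$. Let $e_0,\dots,e_n$ be the signed distances of these numbers from the nearest poles. An aligned joint has $e_j=\pm0$. We shift the lines of integration by $O(1/\kappa)$, without crossing poles, so that all $|e_j|\ge1/\kappa$.

In the odd case this is possible because the $e_j$ can be changed independently. In the even case the only constraint is that $\sum e_j$ is preserved. So the shift is possible unless all $e_j$ have the same sign and $|e_j|<(n+1)/\kappa$. But $\varphi-\varphi'+\sum\theta_j$ is constant on each type, so $\sum e_j$ takes finitely many values. For large $\kappa$ the exceptional case thus forces $\sum e_j=0$, and hence $e_0=0$, which was excluded.

After the shift, the integrand is at most
\[ C\kappa^Ne^{-\kappa|c|}\exp\Bigl(-\sum r_j(\cosh s_j-1)+\frac{|s_0|+|s_n|}2-\sum\mu_{v_j}|s_j-s_{j-1}|\Bigr). \]
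Some $r_k$ is at least $\epsilon/(n+1)$, and $|s_0|+|s_n|\le2|s_k|+\sum|s_j-s_{j-1}|$. Since every $\mu_{v_j}>1/2$, this proves \eqref{e:mbound}. Away from the cone points the same proof allows the final point to vary near $\iota x$. It also allows extra factors $\omega(z)$ and $\omega(z')$, so it bounds the derivatives of $G_c[m]$ in both endpoints.

By \eqref{e:mbound}, the last sum in \eqref{e:div} is $O(\kappa^Ne^{-\kappa T})$. We apply the divergence theorem on $X\setminus\Lambda$, with small discs about the cone points removed, and compute the boundary terms.

\smallskip
\emph{Step 3: local terms.} Consider the flux through a circle of radius $r\to0$ about a cone point. By \eqref{e:mbound}, only chains of length $O(r)$ inside the cone contribute in the limit. By scaling, their flux is $\kappa^{-2}$ times a function of $\kappa r$. It has a limit because the other terms in the divergence theorem do. The limit is therefore a constant times $\kappa^{-2}$.

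In the odd case there is also the short perpendicular chain from $x$ to $\cR x$ across a side. For this chain $G_c[m]$ tends to a normal vector of length $1/(8\kappa)$ as $x$ approaches the side. So these chains contribute a constant times $\kappa^{-1}$.

\smallskip
\emph{Step 4: closed chains.} By Lemma \ref{l:shadow}, the remaining jump of $\Theta$ at a generic point of $\Lambda$ is a sum over the closed chains $c$ based there. Fix one, of length $L$. Choose the chart so that its base point is the origin and $\varphi=\varphi'=0$. Let $M(\xi,\xi')$ be the sum of the second components of $G_{\tilde c}[m]$ over the chains $\tilde c$ near $c$ from $(0,\xi)$ to $\iota(0,\xi')$. The boundary term per unit length is $\chi(L)$ times
\[ \lim_{r\downarrow0}\bigl(M(-r,-r)-M(r,r)\bigr). \]
Move $(\xi,\xi')$ from $(r,r)$ to $(-r,-r)$ along the half-circle through the quadrant $\xi>0>\xi'$. By Lemma \ref{l:shadow} and Step 2, $M$ is continuous with uniformly bounded derivative, except where some $\tilde c$ has $\varphi=\varphi'$. Only the jumps at these points survive as $r\to0$.

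If $\tilde c$ has joints, then $\varphi$ has the sign of $-\xi$ and $\varphi'$ has the sign of $\xi'$. So $\varphi=\varphi'$ occurs only inside the quadrant. There the set of chains with joints is constant, and for each of them $\varphi-\varphi'$ increases through $0$ exactly once. Each keeps a consecutive set $v_k,\dots,v_l$ of the joints of $c$. At the crossing, the multiplier jumps by
\[ \frac{2\pi}\kappa\cos z\;\delta(s_0-\sigma s_n), \]
where we have renumbered the variables for $\tilde c$. The end segments are slightly tilted, so the first and last joints are not aligned, except in one case treated below. The limit of the jump is therefore $J/2\kappa$. Here $J$ is the orbit integral of length $L$ with joints $v_k,\dots,v_l$. It has the shadow convention at the inner joints, and the boundary values given by the tilt at the outer ones.

Two cases give elementary terms instead. An odd chain without joints gives $e^{-\kappa L}/4\kappa$. An even chain with one joint gives a constant multiple of $K_1(\kappa L)/\kappa$. The latter is clear if the joint is not aligned. If it is aligned, the integrand has a double pole at $z=z'$. In the residue, the terms in which the derivative falls on the exponential or on $\cos\frac{z+z'}2$ are odd in $s_0$ when $r=0$, so they integrate to zero. What remains is again a multiple of $K_1(\kappa L)/\kappa$.

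In the odd case the orbit integrals obtained from $c$ add up to $J_c$, modulo a multiple of $e^{-\kappa L}$. To see this, argue as in Lemma \ref{l:shadow}. Apply \eqref{e:delta} to $J_c$ at $v_1,v_2,\dots$, for as long as the tilted first segment can miss these joints. In each resulting term do the same at $v_n,v_{n-1},\dots$ for the last segment, always keeping at least one joint. Every set $v_k,\dots,v_l$ present in the quadrant appears once, with the required boundary values if $k<l$. If $k=l$, a change of boundary value only adds a multiple of $e^{-\kappa L}$.

\smallskip
\emph{Step 5: inversion.} Up to $O(\kappa^{N+1}e^{-\kappa T})$, we have written $\kappa Z$ as a finite linear combination of
\[ 1,\quad \kappa^{-1},\quad e^{-\kappa L},\quad K_1(\kappa L),\quad \kappa K_0(\kappa L) \]
and orbit integrals. For $L<T$ the odd orbit integrals are $\pm\frac14\sum\ell_cJ_c$. The five listed functions are Laplace transforms of distributions that equal
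\[ 0,\quad 1,\quad 0,\quad L^{-1}t(t^2-L^2)_+^{-1/2},\quad -t(t^2-L^2)_+^{-3/2} \]
on $(0,\infty)\setminus\{L\}$. A tempered distribution on $[0,\infty)$ whose Laplace transform is $O(\kappa^{N+1}e^{-\kappa T})$ for real $\kappa\to\infty$ vanishes on $(0,T)$, by the Phragm\'en--Lindel\"of and Paley--Wiener theorems. Since $T$ is arbitrary, Step 1 completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decay}]
Write $s=p+iq\in\C^n$. The polar set $\cP$ of $f$ is a locally finite union of hyperplanes of the form $u_j=i\cdot(\text{real constant})$. Let $\Gamma_t$ be a continuous family of compact $(n-1)$-cycles in the smooth part of $\{h=t\}\setminus\cP$. For an entire function $g$, put
\[ \per g(t)=\int_{\Gamma_t}\frac{g\,f\,ds}{dh}. \]
Such periods are holomorphic in $t$, and $\frac d{dt}\int_{\Gamma_t}\psi=\int_{\Gamma_t}d\psi/dh$ for holomorphic $(n-1)$-forms $\psi$; see \cite{Ph}.

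For $t>L$, the real level set $\{h=t\}$ is a sphere transverse to the radial direction. Replace each of its points $s$ by $\zeta(s)(s+i\epsilon\eta)$, where $\epsilon>0$ is small and the scalar $\zeta(s)=1+O(\epsilon)$ is chosen to keep $h=t$. This gives a cycle that avoids $\cP$. Its periods do not depend on $\epsilon$, and letting $\epsilon\to0$ shows that $b=\per{\cosh s_n}$.

\smallskip
\emph{Step 1: moving cycles off $[-L,L]$.} Consider the vector field $\nu=(\tanh p_1,\dots,\tanh p_n)$. If $\Re u_j=0$ then $u_j(\nu)=0$, because $\tanh$ is odd. So every complex multiple of $\nu$ is tangent to the polar hyperplanes. A direct calculation gives
\[ dh(\nu)=h-\sum_jl_j\frac{\cos q_j}{\cosh p_j},\qquad\text{so}\qquad|dh(\nu)|\ge\dist(h,[-L,L]). \]
The equation $\dot s=\dot t\,\nu/dh(\nu)$ therefore transports cycles along any path in $\C\setminus[-L,L]$, and keeps them off $\cP$.

\smallskip
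\emph{Step 2: crossing the real axis.} A \emph{flat} is an intersection of polar hyperplanes, or $\C^n$ itself. On a flat that is not a point, the variables split into groups with $s_j=\pm a_k+i\cdot(\text{real constant})$, where the $a_k$ are free coordinates. Thus
\[ h=\sum_kR_k\cosh(a_k+i\phi_k),\qquad R_k\ge0,\quad\phi_k\in\R. \]
Since $\min_\pm|\cosh a\mp1|\le|\sinh a|$, the distance from $h$ to the finite set $\{\sum_k\pm R_k\}$ is at most $\sum_k|\partial h/\partial a_k|$. To a flat that is a point we attach the value of $h$ there. Let $E_A$ be the union of these finite sets over all flats that meet $\{|s|\le A\}$. It has $O(A^n)$ elements. By the Borel--Cantelli lemma, almost every real $t_0$ satisfies
\[ \dist(t_0,E_A)\ge A^{-n-2}\qquad\text{for all large integers }A. \]

Fix such a $t_0$. By Step 1 we can move a cycle from $t_0+i$ down to $t_0+i\delta$ with speed $O(1/\Im t)$. It then lies in $\{|s|\le A-1\}$, for an integer $A$ comparable to $\log(1/\delta)$. Take $\delta$ so small that $\delta<A^{-n-2}/2$. At each point of $\{|s|\le A,\ |h-t_0|\le\delta\}$ there is now a vector of norm $O(A^{n+2})$, tangent to the smallest flat through the point, on which $dh=-i$. A partition of unity gives a vector field on this set with the same bound and with $dh=-i$, tangent to all polar hyperplanes. In time $2\delta$ it moves points by $O(\delta A^{n+2})$, which is less than $1$ for small $\delta$. So it carries the cycle to the fiber over $t_0-i\delta$. Step 1 then brings the cycle back over $(L,\infty)$. Hence $b^{t_0}$ exists and is again a period $\per{\cosh s_n}$.

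\smallskip
\emph{Step 3: an estimate for every cycle.} Start with any cycle over $t=5L$, and transport it over the disc $|t-5L|\le3L$. Let $\Sigma$ be the $n$-cycle swept out over the boundary circle. By Cauchy's formula,
\begin{equation}\label{e:tube}
\per g(t)=\frac1{2\pi i}\int_\Sigma\frac{g\,f\,ds}{h-t},\qquad|t-5L|<L.
\end{equation}
We replace $\Sigma$ by a nearby piecewise linear cycle on which $|h-5L|\ge5L/2$ and $|h|\ge3L/2$. For $\lambda\ge1$, let $\Phi_\lambda$ be the map that fixes each $q_j$ and multiplies each $\sinh p_j$ by $\lambda$. It multiplies $\Im h$ by $\lambda$, and
\[ |h\circ\Phi_\lambda-\lambda h|\le\lambda L. \]
On each $p_j$ it acts by the same odd function, whose derivative is at least $1$. So it fixes $\Im u_j$ and does not decrease $|\Re u_j|$. The cycles $\Phi_\lambda\Sigma$ therefore stay a fixed distance from $\cP$. On them $|h-t|\ge\lambda L/2$ whenever $|t-5\lambda L|<\lambda L$. By analytic continuation, \eqref{e:tube} holds for these $t$ with $\Phi_\lambda\Sigma$ in place of $\Sigma$.

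On $\Phi_\lambda\Sigma$ the $q_j$ are bounded and $|h|\ge\lambda L/2$, so
\begin{equation}\label{e:maxp}
\max_j|p_j|=\log\lambda+O(1).
\end{equation}
Expand $ds$ into products that contain one of $dp_j$, $dq_j$ for each $j$. On a simplex of $\Sigma$, the corresponding coordinate projection is either degenerate or injective. This remains true after $\Phi_\lambda$, which acts on each coordinate separately. Hence $\int_{\Phi_\lambda\Sigma}|ds|=O((1+\log\lambda)^n)$. We conclude that, in a sector about the positive real axis,
\begin{equation}\label{e:basic}
|\per g(t)|\le C\,\frac{\log^n|t|}{|t|}\,\sup_{\Phi_\lambda\Sigma}|gf|,\qquad\lambda=|t|/5L\to\infty.
\end{equation}
Bounds obtained in this way may be differentiated, by Cauchy's estimates.

\smallskip
\emph{Step 4: the odd case.} Since $p_0=-p_n$, we have $\sum_j|\Re u_j|\ge2\max_j|p_j|$. By \eqref{e:maxp}, $f=O(\lambda^{-2\mu_*})$ and $\cosh s_n=O(\lambda)$. Now \eqref{e:basic} gives the assertion.

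\smallskip
\emph{Step 5: the even case.} Let $\rho=\max p_j-\min p_j$. Then $\sum_j|\Re u_j|\ge2\rho$, so $f=O(e^{-2\mu_*\rho})$. Put $\partial=\sum_j\partial/\partial s_j$ and
\[ g_\pm=\sum_jl_je^{\pm(s_n-s_j)},\qquad Q=h^2-(\partial h)^2=\sum_{j,k}l_jl_ke^{s_j-s_k}. \]
Both $g_\pm$ and $Q$ are $O(e^\rho)$. Since $\partial f=0$, differentiating the period of the form obtained by contracting $gf\,ds$ with $\partial$ gives
\[ \per{\partial g}=\per{g\,\partial h}'. \]
Take $g=e^{\pm s_n}$, for which $g\,\partial h=\pm(gh-g_\pm)$. Then take $g=g_\pm\partial h$, for which $\partial g=g_\pm h$. The results are
\[ t\per{e^{\pm s_n}}'=\per{g_\pm}',\qquad t\bigl(t\per{g_\pm}\bigr)'=\per{g_\pm Q}'. \]
As $\mu_*>1/2$, the function $g_\pm f$ is bounded, so $\per{g_\pm}'=O(t^{-2}\log^nt)$. The first identity gives $\per{e^{\pm s_n}}=c_0+O(t^{-2}\log^nt)$. If $\mu_*>1$, then $g_\pm Qf$ is bounded too. The second identity gives $\per{g_\pm}'=ct^{-2}+O(t^{-4}\log^nt)$, and the first then yields the sharper expansion.
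\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:main}

Let $P$ be a polygon whose largest angle $\alpha$ exceeds $\pi/2$. Put $\mu=\pi/\alpha\in(1/2,2)\setminus\{1\}$, and let $V$ be the set of vertices of angle $\alpha$. For $v\in V$, let $d(v)$ be the intrinsic distance in $\overline P$ from $v$ to the sides that do not contain $v$. Set
\[ d=\min_{v\in V}d(v),\qquad L=2d. \]
We first list the relevant orbits.

\begin{prop}\label{p:short}
There are closed odd chains of length $L$ with a joint in $V$. Each of them projects to a straight segment of length $d$, traversed twice, that starts at some $v\in V$ and is of one of the following kinds:
\begin{enumerate}
\item[(a)] a perpendicular to an interior point of a side, or a side ending at a right angle;
\item[(b)] a side ending at a vertex $v'$ of angle $\beta>\pi/2$;
\item[(c)] a diagonal ending at a reflex vertex $v'$ of angle $\beta$, and making an angle $\theta'\in[\pi/2,\beta-\pi/2]$ with a side at $v'$.
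\end{enumerate}
If $v'\in V$, the same description holds with $v$ and $v'$ exchanged.
\end{prop}

\begin{proof}
Cut the chain at its joint $v\in V$, and follow the second part by the mirror image of the first. This gives a path of segments from $v$ to $v$ of length $2d$. The open ball of radius $d(v)\ge d$ about $v$ in $X$ is a cone, which the path must leave and re-enter radially. So $d(v)=d$, and the two halves of the path project to the same straight segment in $\overline P$.

If the far endpoint is not a vertex, the path can turn back there only by a perpendicular reflection. If it is a vertex $v'$, the segment makes an angle of at least $\pi/2$ with each side at $v'$ other than itself. Otherwise that side would contain points closer to $v$. This gives the list. Conversely, a shortest path realizing $d$ is a segment of one of these kinds, and it carries a closed odd chain. The last assertion follows by cutting at $v'$.
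\end{proof}

Let $U=\sum\ell_cb_c$, summed over the families of chains in Proposition \ref{p:short}. To compute it, define
\[ F_{v,\theta}(Y)=S_v(2\theta+iu)+S_v(2\theta-iu),\qquad Y=\cosh(u/2). \]
The right side is an even meromorphic function of $u$ with at most simple poles, so it is regular at $u=0$. Hence $F_{v,\theta}$ is meromorphic in $\Re Y>0$, with finitely many poles, all simple and in $(0,1)$. As $Y\to+\infty$, \eqref{e:S} gives
\begin{equation}\label{e:Finf}
F_{v,\theta}(Y)=O(Y^{-2\mu_v}),\qquad F_{v,0}(Y)\sim-\frac{2\sin\pi\mu_v}{\alpha_v}(2Y)^{-2\mu_v}.
\end{equation}
We write $F_0=F_{v,0}$ for $v\in V$, and $\tau=t/L$. For two functions $F,H$ of the above form, put
\[ I_{F,H}(\tau)=\int_1^\tau\frac{F(\tau/Y)}{\sqrt{(\tau/Y)^2-1}}\,\frac{H(Y)}{\sqrt{Y^2-1}}\,\frac{dY}Y. \]
This is symmetric in $F$ and $H$. The theorem rests on the next two propositions.

\begin{prop}\label{p:sum}
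Modulo a $\mu$-negligible function,
\begin{equation}\label{e:U}
U(t)=a\,\frac{\tau F_0(\tau)}{\sqrt{\tau^2-1}}+\tau\sum_ka_kI_{F_k,H_k}(\tau),\qquad a\ge0,\quad a_k>0.
\end{equation}
A segment of kind (b) contributes the pair $(F_0,F_{v',0})$. A segment of kind (c) contributes the pairs $(F_0,F_{v',\theta'})$ and $(F_{v,\theta},F_{v',0})$, where $\theta$ is its angle with a side at $v$. We have $a>0$ if there is a segment of kind (a), or one of kind (c) with $\theta'\in\{\pi/2,\beta-\pi/2\}$.
\end{prop}

\begin{prop}\label{p:nonzero}
The function $U$ is not $\mu$-negligible.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that the largest angle $\alpha$ of $P_2$ exceeds that of $P_1$. By Proposition \ref{p:heat}, $\alpha>\pi/2$. Define $\mu$, $L$ and $U$ from $P_2$. By Corollary \ref{c:negl}, the function $W_L$ of $P_1$ is $\mu$-negligible, while that of $P_2$ equals $\pm U/4$ modulo a $\mu$-negligible function. The two functions $W_L$ are equal, which contradicts Proposition \ref{p:nonzero}. Finally, a polygon is convex exactly when its largest angle is less than $\pi$.
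\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sum}]
In case (a) there is one joint, with $\theta_1=0$. So $h=L\cosh s$ and $f=S_v(2is)$, and the profile is a positive multiple of $\tau F_0(\tau)/\sqrt{\tau^2-1}$.

In cases (b) and (c) there are two joints, with $u_1=s_1+s_2$ and $u_2=s_2-s_1$. Thus
\[ h=L\cosh\frac{u_1}2\cosh\frac{u_2}2,\qquad\cosh s_2=\frac hL+\sinh\frac{u_1}2\sinh\frac{u_2}2. \]
Let $u$ and $u'$ denote the variables belonging to $v$ and $v'$. A side has one lift to $X$, and gives $f=S_v(iu)S_{v'}(iu')$. A diagonal has two lifts. The first and last segments of the chain lie on opposite lifts, and the middle segment lies on either one. So the chain changes lift at exactly one joint, where its angle is $\pm2\theta$ or $\pm2\theta'$. The angle at the other joint is $0$. Adding the four possibilities gives
\[
S_v(iu)\bigl[S_{v'}(2\theta'+iu')+S_{v'}(2\theta'-iu')\bigr]+\bigl[S_v(2\theta+iu)+S_v(2\theta-iu)\bigr]S_{v'}(iu').
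\]
In both cases the amplitude is even in each variable, so $\cosh s_2$ may be replaced by $h/L$. Changing variables to $\cosh(u/2)$ and $\cosh(u'/2)$ gives positive multiples of $\tau I_{F,H}$ for the stated pairs.

If a bracket comes from an aligned joint, then by \eqref{e:pole} and the shadow convention it equals the regular function $F$ plus $\delta$. The delta function removes that joint, and leaves a positive multiple of the term of kind (a) for the other vertex. If that vertex lies in $V$, this increases $a$. Otherwise the term is $\mu$-negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nonzero}]
Suppose that the right side of \eqref{e:U}, which we again call $U$, is $\mu$-negligible. Substituting $Y=\tau^r$, $0\le r\le1$, shows that each $I_{F_k,H_k}$ is holomorphic in $\{\Re\tau>0\}\setminus(0,\tau_1]$ for some $\tau_1<1$. In particular it is holomorphic at $\tau=1$.

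\smallskip
\emph{Crossing near $L$.} Take $t_0\in(\tau_1L,L)$. Continuation along the loop fixes each $I_{F_k,H_k}$ and changes the sign of $\sqrt{\tau^2-1}$. Hence
\[ U-U^{t_0}=2a\,\tau F_0(\tau)/\sqrt{\tau^2-1}. \]
This must have the form \eqref{e:negl}. Since $\mu\ne1$, \eqref{e:Finf} forces $a=0$. So there are no segments of kind (a), and $\pi/2<\theta'<\beta-\pi/2$ for every segment of kind (c). If both ends of a diagonal lie in $V$, this holds at both ends.

\smallskip
\emph{Crossing near $0$.} Choose $\tau_0=t_0/L\in(0,1)$ smaller than all poles of the $F_k$ and $H_k$, and not a product of two poles. The boundary values of $I=I_{F,H}$ are
\[ I(\tau_0\pm i0)=\int_{\tau_0}^1\frac{F(\tau_0/Y\pm i0)}{\sqrt{1-(\tau_0/Y)^2}}\,\frac{H(Y\pm i0)}{\sqrt{1-Y^2}}\,\frac{dY}Y. \]
Their difference is a sum of residues. We continue it through the lower half-plane to $\tau>1$, which turns $\sqrt{1-(\tau/Y)^2}$ into $i\sqrt{(\tau/Y)^2-1}$. This gives
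\begin{equation}\label{e:jump}
I^{t_0}-I=-2\pi\sum_{Y_0}\frac{\Res_{Y_0}H}{\sqrt{1-Y_0^2}}\,\frac{F(\tau/Y_0)}{\sqrt{\tau^2-Y_0^2}}+(F\leftrightarrow H),
\end{equation}
where $Y_0$ runs over the poles of $H$ in $(0,1)$. If the surviving factor $F$ belongs to a vertex outside $V$, the term is $o(\tau^{-1-2\mu})$. So we only need the poles of the factor at $v'$ when the other end $v$ lies in $V$.

Write $Y=\cos(\phi/2)$ with $0<\phi<\pi$. There are three possibilities.
\begin{itemize}
\item If $\beta>\pi$, then $F_{v',0}=2S_{v'}(\phi)$ has no pole in this range.
\item If $\pi/2<\beta<\pi$, then $F_{v',0}$ has exactly one, at $\phi=2\beta-\pi$.
\item In case (c), the poles of $F_{v',\theta'}=S_{v'}(2\theta'-\phi)+S_{v'}(2\theta'+\phi)$ are those of the two positive numbers $2\theta'-\pi$ and $2\beta-\pi-2\theta'$ that are less than $\pi$. Their sum is $2\beta-2\pi<2\pi$, so there is at least one pole.
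\end{itemize}
By \eqref{e:pole}, the polar part at each of these poles $\phi_0$ is a positive multiple of $1/(\phi_0-\phi)$. Since $Y$ decreases with $\phi$, all the residues in $Y$ are positive. Moreover, whenever such a pole occurs, the surviving factor is $F_0$. Indeed, the factor $F_{v,\theta}$ of a diagonal is paired with $F_{v',0}$ for a reflex vertex $v'$.

By \eqref{e:Finf} and \eqref{e:jump}, it follows that $U^{t_0}-U=Ct^{-2\mu}+o(t^{-2\mu})$, where each such pole makes a nonzero contribution to $C$, and all contributions have the same sign. Negligibility forces $C=0$. So there are no segments of kind (c), and none of kind (b) with $\beta<\pi$.

\smallskip
\emph{The first sheet.} The only segments left are sides with two reflex endpoints, and there is at least one by Proposition \ref{p:short}. In particular $\mu<1$. By \eqref{e:S}, both $F_0$ and $F_{v',0}$ are negative on $[1,\infty)$, so every integrand in \eqref{e:U} is positive. Using \eqref{e:Finf}, and keeping only $1\le Y\le2$ for the lower bound, we find
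\[ c\,t^{-2\mu}\le U(t)\le C\,t^{-2\mu}\log t \]
for large $t$, with $c>0$. Since $0<2\mu<2$, this is incompatible with \eqref{e:negl}.
\end{proof}

\end{document}
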